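# From average-case to worst-case graph layouts: approximating treedepth, pathwidth and cutwidth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a constant-factor approximation for treedepth in time $2^{O(\mathrm{tw})}n^{O(1)}$, answering a 2014 question of Reidl, Rossmanith, Sánchez Villaamil and Sikdar. In polynomial time we approximate treedepth within $O(\sqrt{\log \mathrm{tw}})$, and pathwidth and cutwidth within $O(\sqrt{\log n}\log\log n)$. The best previous ratio in terms of $n$ was $O(\log n)$ for all three. We also give a polynomial-time constant-factor approximation for searching trees with non-uniform query costs. These results follow from two rounding theorems: a random elimination forest, or a random vertex order, can be replaced by a single one in which every vertex pays at most a constant times its expected cost.

## 1. Introduction

Graphs are finite and simple, and $n=|V(G)|$. We write tw, pw and cw for treewidth, pathwidth and cutwidth.

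An *elimination forest* of $G$ is a rooted forest $F$ on $V(G)$ in which one end of every edge of $G$ is an ancestor of the other. Let $A_F(v)$ be the set of ancestors of $v$, including $v$. Given positive integer vertex costs $c$, the *depth* of $v$ is $c(A_F(v))$, and $\mathrm{td}_c(G)$ is the least possible maximum depth. Unit costs give the *treedepth* $\mathrm{td}(G)$, which exceeds $\mathrm{tw}(G)$.

### Previous results

**Treedepth.** Reidl et al. [15] compute treedepth exactly in time $2^{O(\mathrm{td}\cdot\mathrm{tw})}n$. They asked for a constant-factor approximation in single-exponential time. The best polynomial-time ratios are $O(\mathrm{tw}\log^{3/2}\mathrm{tw})$, by Czerwiński, Nadara and Pilipczuk [8], and $O(\log n)$, by Anand [1]. A constant ratio in polynomial time would imply P = NP, and the same holds for pathwidth and cutwidth (Bonnet [5]).

**Pathwidth and cutwidth.** Bansal, Katzelnick and Schwartz [3] improved the long-standing ratio $O(\log^{3/2}n)$ to $\log^{1+o(1)}n$. Anand [1] then reached $O(\log n)$, the integrality gap of the standard linear programs. For pathwidth there is also the incomparable ratio $O(\mathrm{tw}\sqrt{\log\mathrm{tw}})$ [12].

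**Tree search.** For a tree $T$, $\mathrm{td}_c(T)$ is the optimal worst-case cost of binary search in $T$ with query costs $c$. Dereniowski, Kosowski, Uznański and Zou [9] gave a quasi-polynomial approximation scheme and a polynomial-time $O(\sqrt{\log n})$-approximation. Whether a constant ratio is possible in polynomial time was open (see [17]).

### New results

**Theorem 1.**

- (a) A deterministic algorithm approximates $\mathrm{td}_c(G)$ within an absolute constant, in time $2^{O(\mathrm{tw}(G))}$ times a polynomial in the input size. In particular, treedepth has a constant-factor approximation in time $2^{O(\mathrm{td})}n^{O(1)}$, and tree search has one in polynomial time.
- (b) In randomized polynomial time, treedepth can be approximated within $O(\sqrt{\log(\mathrm{tw}(G)+2)})$, and within $O_h(1)$ on $K_h$-minor-free graphs.

**Theorem 2.** In randomized polynomial time, pathwidth and cutwidth can be approximated within $O(\sqrt{\log n}\log\log n)$, and the pathwidth of planar graphs within $O(\log\log n)$.

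The algorithms output the corresponding forests, decompositions and orders. The constants are large and have not been optimized.

For a vertex set $Y$, let $N(Y)$ be the set of vertices outside $Y$ with a neighbor in $Y$. For a vertex order $\pi$, the *bag* of $v$ is $B_\pi(v)=\{v\}\cup N(L)$, where $L$ is the prefix of $\pi$ ending with $v$. The bags, taken in order, form a path decomposition.

Throughout, a *random* object is a uniformly chosen entry of an explicitly given list. Our main technical results are the following.

**Theorem 3.** Given $G$, $c$ and a random elimination forest $F$, one can compute in polynomial time an elimination forest $F'$ with $c(A_{F'}(v))\le 512\,\mathbb E\,c(A_F(v))$ for every vertex $v$.

**Theorem 4.** There is an absolute constant $\kappa$ such that, given a graph and a random vertex order $\pi$, one can compute in polynomial time an order $\sigma$ with $|B_\sigma(v)|\le\kappa\,\mathbb E|B_\pi(v)|$ for every vertex $v$.

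### Method and credit

Our refinement step resembles the one that Kim, Oum, Paul, Sau and Thilikos [13] use to approximate tree-cut width. They repeatedly replace an unfinished piece by a star of pieces. To prove that a good star exists, they weight the piece by its boundary, orient an optimal decomposition towards the heavy side, and cut at a sink.

Our step applies to a distribution of decompositions (Lemma 6). If the outcomes disagree about the heavy side, a constant number of them split the piece into light pieces. If they agree, we cut out their consensus and continue inside it at a larger scale. The scales grow geometrically, so the last step pays for all the earlier ones.

We also use multiplicative weights [2], the average-case analysis of Charikar and Chatziafratis [6] in Szyfelbein's vertex form [17], and linked orders [11, 18]. A precursor of Theorem 3 for trees is the factor-2 LP rounding of Sadeh, Kaplan and Zwick [16].

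Apart from textbook facts, the proofs rely on three published results.

- **(E1)** [4] A tree decomposition of width $O(\mathrm{tw}+1)$ can be computed in time $2^{O(\mathrm{tw})}n$.
- **(E2)** [10] Call $S$ a *$\delta$-separator* if every component of $G-S$ has at most $\delta n$ vertices. If $G$ has a $2/3$-separator of size $k$, then a $3/4$-separator of size $O(k\sqrt{\log(k+1)})$ can be found in randomized polynomial time. On $K_h$-minor-free graphs, size $O_h(k)$ can be achieved.
- **(E3)** The problem of finding an interval supergraph with the fewest edges (counting all its edges) has a randomized polynomial-time $O(\sqrt{\log n}\log\log n)$-approximation [7]. On planar graphs the ratio is $O(\log\log n)$ [14].

Our algorithms use randomness only inside (E2) and (E3). By repeating each call and keeping the best answer, we may assume that all calls succeed, with high probability.

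## 2. Three tools

A *measure* is a nonnegative rational weighting of the vertices. In Lemmas 5 and 6, $H$ is a graph with vertex costs $c$.

**Lemma 5 (thresholds).** Let $K$ be a random vertex set, let $f(v)=\Pr[v\in K]$, and let $0<a<b\le1$. For some $\theta\in[a,b]$, the set $Y=\{v:f(v)\ge\theta\}$ satisfies $c(N(Y))\le\mathbb E\,c(N(K))/(b-a)$.

*Proof.* If $uv$ is an edge, then $f(v)\le f(u)+\Pr[u\in N(K)]$. Hence $u\in N(Y)$ only if $f(u)<\theta\le f(u)+\Pr[u\in N(K)]$. Integrate over $\theta$. ∎

There are at most $|V(H)|+1$ candidates for $Y$, so we can find it efficiently.

**Lemma 6 (star step).** Let $\mu$ be a measure with $\mu(V(H))\le m$, where $m>0$. Call a set *heavy* if its measure exceeds $m/2$, and *light* otherwise. Let $X$ be a random vertex set, and let $K$ be the heavy component of $H-X$, or $\emptyset$ if there is none. Let $1/\varepsilon\ge2$ be an integer.

In polynomial time one can find a set $S$ with
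$$c(S)\le (8/\varepsilon)\,\mathbb E\,c(X)$$
such that, if $H-S$ has a heavy component $D$, then $\Pr[v\in K]\ge1-\varepsilon$ for all $v\in D$.

*Proof.* Put $x=\mathbb E\,c(X)$ and $f(v)=\Pr[v\in K]$. Since $N(K)\subseteq X$, Lemma 5 gives a set $Y$ with $c(N(Y))\le2x/\varepsilon$ such that $f\ge1-\varepsilon$ on $Y$ and $f<1-\varepsilon/2$ on $U=V(H)\setminus Y$.

Take $r=3/\varepsilon$ independent copies $(X_i,K_i)$ of $(X,K)$, and consider
$$\frac2m\,\mu(U\cap K_1\cap\dots\cap K_r)+\frac1{2rx}\sum_{i=1}^r c(X_i),$$
omitting the second term if $x=0$. Its expectation is at most $2e^{-3/2}+1/2<1$. By the method of conditional expectations, we find outcomes for which it is less than $1$.

Let $S=N(Y)\cup X_1\cup\dots\cup X_r$. Then $c(S)\le2x/\varepsilon+2rx=8x/\varepsilon$.

A heavy component $D$ of $H-S$ lies in every $K_i$. Since $U\cap K_1\cap\dots\cap K_r$ is light, $D$ meets $Y$. As $D$ is connected and avoids $N(Y)$, we get $D\subseteq Y$. ∎

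**Lemma 7 (multiplicative weights).** Suppose each object in some family has an integer loss vector $\ell\in[0,\rho]^V$, where $|V|=n$. Suppose an oracle, given a positive probability measure $\mu$ on $V$, returns an object with $\sum_v\mu(v)\ell(v)\le\Lambda$. Assume $\rho\le2n\Lambda$. Then $O(n\log 2n)$ oracle calls yield a random object with $\mathbb E\,\ell(v)\le3\Lambda$ for all $v$. The value $\Lambda$ need not be known.

*Proof.* Start with unit weights on $V$. In each of $T=\lceil4n\ln 2n\rceil$ rounds, call the oracle with the normalized weights, obtain a loss vector $\ell_i$, and multiply the weight of each $v$ by $1+\ell_i(v)/\rho$.

The final total weight is at most $ne^{T\Lambda/\rho}$. Since $1+y\ge e^{y/2}$ on $[0,1]$, the final weight of $v$ is at least $\exp(\sum_i\ell_i(v)/(2\rho))$. Hence
$$\frac1T\sum_i\ell_i(v)\le2\Lambda+\frac{2\rho\ln n}{T}\le3\Lambda.$$
Output the list of the $T$ objects. ∎

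## 3. Rounding elimination forests

In an elimination forest, every nonempty connected vertex set of $G$ has a *top* vertex, which belongs to the set and is an ancestor of all its members.

**Proof of Theorem 3.** Fix a connected set $R\subseteq V(G)$, and write $A(v)$ for the random set $A_F(v)\cap R$. By induction on $|R|$, we construct an elimination forest of $G[R]$ in which each $v$ has depth at most $512\,\mathbb E\,c(A(v))$. Applying this to the components of $G$ proves the theorem.

A measure $p$ on $R$ *fits* $v$ if it is supported on $A(v)$ and $p(u)\le c(u)$ for all $u$. Call a nonempty set $C\subseteq R$ *$s$-coherent* if each outcome $F$ is equipped with a measure $p_F$ on $R$ of total mass $s$, such that
$$\Pr[p_F\text{ fits }v]\ge3/4\qquad\text{for all }v\in C.$$
The set $R$ is $1$-coherent: put unit mass on its top vertex. No set is $s$-coherent for $s>c(R)$.

Suppose $C$ is $s$-coherent. Put $\mu=\mathbb E\,p_F$, and call $D\subseteq R$ light if $\mu(D)\le s/2$ and heavy otherwise. When $p_F$ fits $v$, we have $c(A(v)\setminus D)\ge s-p_F(D)$. So for every $v\in C$ and every light $D$,
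$$\mathbb E\,c(A(v)\setminus D)\ge 3s/4-\mu(D)\ge s/4.\tag{1}$$

**Claim.** We can find $S\subseteq C$ with $c(S)\le64s$ such that the heavy component of $G[C]-S$, if there is one, is $2s$-coherent.

To prove the claim, construct a set $X_F$ for each outcome $F$ as follows. Start with $X_F=\emptyset$. While $G[C]-X_F$ has a heavy component whose top vertex $r$ satisfies $c(A(r))\le2s$, add $r$ to $X_F$.

The successive heavy components are nested, so all added vertices are ancestors of the last one. Hence $c(X_F)\le2s$. Let $K_F$ be the final heavy component, or $\emptyset$ if there is none.

If $K_F\neq\emptyset$, its top vertex $r$ has $c(A(r))>2s$. Let $p'_F$ be the restriction of $c$ to $A(r)$, scaled down to mass $2s$. This measure fits every vertex of $K_F$. If $K_F=\emptyset$, put $p'_F=2p_F$.

Apply Lemma 6 to $G[C]$, $\mu$ and $X_F$, with $m=s$ and $\varepsilon=1/4$. We get $c(S)\le32\cdot2s$, and the measures $p'_F$ show that a heavy component is $2s$-coherent. This proves the claim.

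Now start with $C_0=R$. Apply the claim to the $2^j$-coherent set $C_j$ to obtain $S_j$, and let $C_{j+1}$ be the heavy component of $G[C_j]-S_j$. Stop when there is none.

The forest for $G[C_j]$ consists of a path on $S_j$, possibly empty, with forests for the components of $G[C_j]-S_j$ hanging below it. Light components are proper subsets of $R$, so their forests come from the induction hypothesis.

Let $j$ be the last index with $v\in C_j$. The ancestors of $v$ in $S_0\cup\dots\cup S_j$ cost less than $128\cdot2^j$. If $v\in S_j$, it has no other ancestors, and (1) with $D=\emptyset$ gives the required bound. Otherwise $v$ lies in a light component $D$. By (1), its depth is at most
$$128\cdot2^j+512\,\mathbb E\,c(A(v)\cap D)\le512\,\mathbb E\,c(A(v)).$$

The sets $R$ that arise form a laminar family, so there are at most $2n$ of them. Each requires at most $1+\log_2c(R)$ applications of the claim. ∎

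## 4. Approximating treedepth

Let $\mu$ be a positive measure and $C$ a connected set. Let $\mathrm{sep}(C)$ be the least cost of a set whose removal from $G[C]$ leaves only components of measure at most $\mu(C)/2$. An *$\alpha$-separator oracle* returns a set $S_C\subseteq C$ of cost at most $\alpha\cdot\mathrm{sep}(C)$ whose removal leaves only components of measure at most $\frac45\mu(C)$. Here $\alpha\ge1$.

The next lemma is the argument of [6, 17], included for completeness.

**Lemma 8.** Let $\mu$ be a positive probability measure. Recursively removing the sets $S_C$ gives an elimination forest $F$ with $\sum_v\mu(v)\,c(A_F(v))\le10\alpha\,\mathrm{td}_c(G)$.

*Proof.* The left side is at most $\sum_C\mu(C)c(S_C)$, summed over the sets $C$ of the recursion.

Fix an optimal forest $F^*$. Let $Z_y$ be the set of vertices whose subtree in $F^*$ has measure greater than $y$. Every component of $G-Z_y$ has measure at most $y$, since it lies in the subtree of its top vertex. Moreover,
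$$\int_0^\infty c(Z_y)\,dy=\sum_v\mu(v)\,c(A_{F^*}(v))\le\mathrm{td}_c(G).$$

For $y\in I_C=(\frac25\mu(C),\frac12\mu(C)]$ we have $c(Z_y\cap C)\ge\mathrm{sep}(C)$. Therefore
$$\mu(C)c(S_C)\le10\alpha\int_{I_C}c(Z_y\cap C)\,dy.$$
If $C'\subsetneq C$ both occur in the recursion, then $I_C\cap I_{C'}=\emptyset$. So for each $y$, the sets $C$ with $y\in I_C$ are pairwise disjoint. Summing over $C$ proves the lemma. ∎

**Proof of Theorem 1.** Use Lemma 8 as the oracle in Lemma 7, with depths as losses and $\rho=c(V(G))\le n\,\mathrm{td}_c(G)$. This gives a random forest in which every vertex has expected depth at most $30\alpha\,\mathrm{td}_c(G)$. Theorem 3 turns it into an $O(\alpha)$-approximation. It remains to implement the separator oracle.

Put $M=100|C|$ and $q(v)=\lceil M\mu(v)/\mu(C)\rceil$ for $v\in C$. Then $M\le q(C)\le1.01M$, and two facts follow.

- A set attaining $\mathrm{sep}(C)$ leaves components of $q$-weight at most $0.51M\le\frac23q(C)$.
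- A set of $q$-weight at most $\frac34q(C)$ has measure at most $\frac45\mu(C)$.

(a) Components of weight at most $\frac23q(C)$ can be grouped into two sides, each of weight at most $\frac23q(C)$. So it suffices to partition $C$ into a cheapest possible separator and two such sides with no edge between them.

Dynamic programming on the decomposition from (E1) does this in time $2^{O(\mathrm{tw})}$ times a polynomial. A state consists of a 3-coloring of a bag and the two side weights, which are integers at most $101n$. Its value is the least separator cost. This gives $\alpha=1$.

(b) Costs are now $1$, so $\mathrm{sep}(C)\le\mathrm{tw}(G)+1$. Attach $q(v)-1$ leaves to each vertex $v$ of $G[C]$. For $h\ge3$ this preserves $K_h$-minor-freeness. The new graph has $q(C)$ vertices and a $2/3$-separator of size $\mathrm{sep}(C)$.

Apply (E2), and replace each new leaf in the output by its neighbor. Every remaining component of $G[C]$ has $q$-weight at most $\frac34q(C)$. This gives $\alpha=O(\sqrt{\log(\mathrm{tw}(G)+2)})$ in general, and $\alpha=O_h(1)$ in the minor-free case. ∎

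*Remark.* An elimination forest gives a search strategy: always query the top vertex of the set of remaining candidates. Some definitions of tree search do not require the target itself to be queried. For that variant, use the costs $c'(v)=\min\{c(v),c(N(v))\}$. Identifying $v$ requires querying $v$ or all its neighbors, so $c'(v)\le\mathrm{OPT}$ and $\mathrm{td}_{c'}\le2\,\mathrm{OPT}$. A query to $v$ can be simulated at cost $c'(v)$, so the ratio remains constant.

## 5. Rounding vertex orders

In this section $H$ is a graph on vertex set $V$, with unit costs. The function $Y\mapsto|N(Y)|$ is submodular. It can therefore be minimized in polynomial time over all sets lying between two given sets.

### 5.1 Layouts and linked orders

A *layout* is an ordered partition $(D_1,D_2,\dots)$ of $V$. Write $Y_i=D_1\cup\dots\cup D_i$. The *width* of the layout is $\max_i|N(Y_i)|$. Empty parts are always discarded. We use three simple facts.

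- **(L1)** Restricting a layout to an induced subgraph does not increase its width. When an order $\pi$ is restricted to $H[D]$, the bag of $v$ becomes a subset of $B_\pi(v)\cap D$.
- **(L2)** If the width is $w$ and $U\subseteq D_i$, then $|N(Y_{i-1}\cup U)|\le2w+|N_{H[D_i]}(U)|$. Indeed, each such neighbor lies in $N(Y_{i-1})$, $N(Y_i)$ or $N_{H[D_i]}(U)$.
- **(L3)** The components of $H-S$, followed by the singletons of $S$, form a layout of width at most $|S|$.

For an order $v_1,\dots,v_n$, write $L_h=\{v_1,\dots,v_h\}$. A *$t$-block* is a possibly empty set of consecutive vertices $v_h$, each with $|N(L_h)|\ge t$. The order is *linked* if, for every $t>0$ and every nonempty $t$-block, there are $\lceil t\rceil$ vertex-disjoint paths, each of which meets the bag of every vertex of the block.

**Lemma 9.** Any order can be made linked in polynomial time without increasing the size of any vertex's bag.

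*Proof.* Let $\{v_i,\dots,v_j\}$ be a $t$-block. A path in $H-L_i$ from $N(L_i)$ to $V\setminus L_j$ meets $N(L_h)$ for each $i\le h\le j$, at its first vertex outside $L_h$. So $\lceil t\rceil$ disjoint such paths suffice for this block. If they exist, a flow computation finds them.

Otherwise Menger's theorem gives a set $S$ with $|S|<t$ meeting all such paths. Add to $L_i$ all vertices reachable from $N(L_i)\setminus S$ in $H-L_i-S$. The resulting set lies between $L_i$ and $L_j$, and its neighborhood is contained in $S$. Hence a set $Y$ minimizing $|N(Y)|$ subject to $L_i\subseteq Y\subseteq L_j$ has $|N(Y)|<t$.

Move $Y$ to the front, preserving the order within $Y$ and within its complement. The prefix of $v_h$ changes only if $i<h\le j$, and then it becomes $L_h\cap Y$ or $L_h\cup Y$. Both sets lie between $L_i$ and $L_j$, so both have at least $|N(Y)|$ neighbors. By submodularity, both have at most $|N(L_h)|$ neighbors.

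Thus no bag grows, and the bag of the last vertex of $Y$ shrinks. This can happen at most $n^2$ times. ∎

### 5.2 One scale

Fix $s\ge1$ and put $t=1.1s$. Let $\pi$ be a random order. Let $P$ be a random path of $H$, independent of $\pi$, such that
$$\Pr[u\in P]\le1/s\qquad\text{for all }u\in V.\tag{2}$$
Give each path a direction. Put $\mathrm{cov}(D)=\Pr[P\text{ meets }D]$, and call $D$ *thin* if $\mathrm{cov}(D)\le0.7$.

**Proposition 10.** In polynomial time one can compute a layout of width $O(s)$ in which each part $D$ satisfies one of the following:

1. $D$ is a singleton;
2. $D$ is thin;
3. each outcome $\pi$ has a specified $t$-block $K_\pi$, and $\Pr[v\in K_\pi]\ge0.9$ for all $v\in D$.

The proof uses two lemmas. Call a prefix $L$ of an order *cheap* if $|N(L)|<t$. Both $\emptyset$ and $V$ are cheap.

**Lemma 11 (sweep).** In polynomial time one can compute a layout of width at most $88s$ with the following property. For each part $D$ that is not thin, every outcome $\pi$ has two specified consecutive cheap prefixes $L^-_\pi\subsetneq L_\pi$ such that
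$$\mathrm{cov}(D\cap L^-_\pi)\le0.6\ \text{ for all }\pi,\qquad\Pr[v\in L_\pi]\ge1/80\ \text{ for all }v\in D.$$

*Proof.* We construct $\emptyset=Y_0\subseteq Y_1\subseteq\cdots$. At step $i$, let $Z=V\setminus Y_{i-1}$. If $\mathrm{cov}(Z)\le0.6$, make $Z$ the last part and stop.

Otherwise let $L_\pi$ be the shortest cheap prefix of $\pi$ with $\mathrm{cov}(Z\cap L_\pi)>0.6$, and let $L^-_\pi$ be the preceding cheap prefix. Put $f_i(v)=\Pr[v\in L_\pi]$. Call a set $Y$ *$i$-feasible* if
$$\{f_i\ge1/40\}\subseteq Y\subseteq\{f_i\ge1/80\}.$$
Take an $i$-feasible set $Y'$ minimizing $|N(Y')|$, and put $Y_i=Y'\cup Y_{i-1}$.

*Width.* We show by induction that $Y_i$ is also an $i$-feasible minimizer. This is clear for $i=1$. As $Z$ shrinks, each $L_\pi$ grows, so $f_i\ge f_{i-1}$. Hence $Y_i$ is $i$-feasible and $Y'\cap Y_{i-1}$ is $(i-1)$-feasible. By submodularity and the minimality of $Y_{i-1}$,
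$$|N(Y_i)|\le|N(Y')|+|N(Y_{i-1})|-|N(Y'\cap Y_{i-1})|\le|N(Y')|.$$
By Lemma 5, this minimum is at most $80t=88s$. The part $Y_i\setminus Y_{i-1}$ lies in $Z\cap\{f_i\ge1/80\}$, so it has the two stated properties.

*Progress.* Fix $\pi$ and write $L=L_\pi$. By (2), $\mathbb E|P\cap N(L)|<1.1$. So $P$ has two or more vertices in $N(L)$ with probability less than $0.55$. Hence, with probability greater than $1/20$, the path $P$ contains a vertex $z\in Z\cap L$ and at most one vertex of $N(L)$.

In that case one of the two subpaths from $z$ to an end of $P$ avoids $N(L)$, and so lies in $L$. Thus $L$ contains the first or the last vertex of $P$ in $Z$.

For $u\in Z$, let $\nu(u)$ be the probability that $u$ is the first or the last vertex of $P$ in $Z$. Then $\nu(Z)\le2$, and $\nu(Z\cap L_\pi)>1/20$ for every $\pi$. Averaging over $\pi$ gives $\sum_{u\in Z}\nu(u)f_i(u)>1/20$. So some $u\in Z$ has $f_i(u)>1/40$, and this $u$ belongs to $Y_i$. The construction therefore ends within $n+1$ steps. ∎

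The next lemma iterates the star step using boundary weights, as in [13].

**Lemma 12.** Put $\varepsilon=1/4000$. Let $D$ be a part of a layout of width at most $88s$, and let $X$ be a random vertex set with $\mathbb E|X|\le4s$. In polynomial time one can find $S\subseteq D$ with $|S|=O(s)$ such that each component $D'$ of $H[D]-S$ is thin or *concentrated*.

Here concentrated means that each outcome of $X$ has a specified set $Q$, connected or empty and disjoint from $X$, such that $\Pr[v\in Q]\ge1-\varepsilon$ for all $v\in D'$.

*Proof.* A *$U$-segment* is a maximal subpath of $P$ contained in $U$. Put $a=8/\varepsilon$. For $U\subseteq D$, define a measure on $U$ by
$$\mu_U(u)=s\Pr[\text{a }U\text{-segment starts at }u]+4a\Pr[u\in X],$$
and let $m(U)=\mu_U(U)$. Note that $\mathrm{cov}(U)\le m(U)/s$.

Write $D=Y_i\setminus Y_{i-1}$. A $D$-segment starts at the first vertex of $P$, at a vertex of $N(Y_{i-1})$, or immediately after a vertex of $N(Y_i)$. By (2), $m(D)\le177s+16as=O(s)$.

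Process sets recursively, starting with $U=D$. If $m(U)\le0.7s$, stop, since all subsets of $U$ are thin. Otherwise apply Lemma 6 to $H[U]$, $\mu_U$ and $X\cap U$, with $m=m(U)$. It gives a set $S_U$ with
$$|S_U|\le a\,\mathbb E|X\cap U|\le m(U)/4.$$
A heavy component of $H[U]-S_U$ is concentrated. Recurse on each light component $U'$.

A $U'$-segment starts either where a $U$-segment starts or immediately after a vertex of $S_U$. By (2),
$$m(U')\le\mu_U(U')+|S_U|\le\tfrac34m(U).$$
So the recursion has $O(1)$ levels. The sets $U$ on one level are disjoint, so their separators have total size at most $a\,\mathbb E|X|=O(s)$. Let $S$ be the union of all the sets $S_U$. ∎

**Proof of Proposition 10.** We first obtain a layout of width $O(s)$ with condition 3 replaced by the following weaker one.

> **3′.** There are an event $\mathcal E$ with $\Pr[\mathcal E]\ge1/200$ and $t$-blocks $K_\pi$ for $\pi\in\mathcal E$, such that $\Pr[v\in K_\pi\mid\mathcal E]\ge0.95$ for all $v\in D$.

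Take the layout of Lemma 11 and a part $D$ that is not thin. Let $z_\pi$ be the last vertex of $L_\pi$, and put
$$X_\pi=N(L^-_\pi)\cup N(L_\pi)\cup\{z_\pi\},\qquad K_\pi=L_\pi\setminus(L^-_\pi\cup\{z_\pi\}).$$
Then $|X_\pi|\le2t+1\le4s$. The set $K_\pi$ is a $t$-block, because the two cheap prefixes are consecutive.

Apply Lemma 12 and refine $D$ as in (L3). Do this for every part that is not thin. By (L2), the width remains $O(s)$.

Consider a concentrated component $D'$ with its sets $Q_\pi$. Since $Q_\pi$ is connected or empty and avoids $X_\pi$, it lies in $L^-_\pi$, in $K_\pi$, or outside $L_\pi$. Any $v\in D'$ lies in $Q_\pi\cap L_\pi$ with probability at least $1/80-\varepsilon>1/100$. So one of the events $\{Q_\pi\subseteq K_\pi\}$ and $\{Q_\pi\subseteq L^-_\pi\}$ has probability at least $1/200$. Call it $\mathcal E$. Then
$$\Pr[v\in Q_\pi\mid\mathcal E]\ge1-200\varepsilon=0.95\qquad\text{for all }v\in D'.$$

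If $\mathcal E$ is the first event, $D'$ satisfies 3′. If it is the second, every fixed path meeting $D'$ meets $D'\cap L^-_\pi$ with conditional probability at least $0.95$. Hence
$$0.95\,\mathrm{cov}(D')\le\mathbb E[\mathrm{cov}(D'\cap L^-_\pi)\mid\mathcal E]\le0.6,$$
and $D'$ is thin. This proves the weaker statement.

We now enlarge the events. Let $D$ be a part of type 3′ whose event has $\Pr[\mathcal E]<1$. Apply the weaker statement to $H$ with the same $P$, and with $\pi$ conditioned on the complement of $\mathcal E$. Restrict the resulting layout to $D$ and substitute it for $D$.

All three types pass to nonempty subsets. A new part of type 3′ comes with an event $\mathcal E'$ disjoint from $\mathcal E$. Assign it the event $\mathcal E\cup\mathcal E'$, using the old blocks on $\mathcal E$ and the new ones on $\mathcal E'$. The conditional bound $0.95$ is preserved, and the probability of the complementary event is multiplied by at most $199/200$.

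Perform 600 rounds, treating all such parts in each round. By (L1) and (L2), the width is still $O(s)$. Every remaining event has probability at least $1-(199/200)^{600}>0.95$. Put $K_\pi=\emptyset$ outside the event. Since $0.95^2>0.9$, condition 3 holds. ∎

### 5.3 Proof of Theorem 4

Let $Ws$ bound the width in Proposition 10, where $W\ge1$ is an absolute constant, and put $\kappa=110W$. We use induction on $|V|$. If $H$ is disconnected, concatenate orders of its components. So assume that $H$ is connected and, by Lemma 9, that every outcome $\pi$ is linked.

Call a nonempty set $C$ *$s$-coherent* if each outcome $\pi$ is equipped with a family $\mathcal P_\pi$ of $\lceil s\rceil$ disjoint paths of $H$, such that
$$\Pr[\text{every path of }\mathcal P_\pi\text{ meets }B_\pi(v)]\ge0.9\qquad\text{for all }v\in C.$$
The set $V$ is $1$-coherent, because a path from the first to the last vertex of $\pi$ meets every bag. No set is $s$-coherent for $s>|V|$.

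Given an $s$-coherent set $C$, define $P$ by choosing an independent copy $\pi'$ of $\pi$ and then a uniformly random member of $\mathcal P_{\pi'}$. This path satisfies (2).

When all paths of $\mathcal P_\pi$ meet $B_\pi(v)$, those that avoid a set $D$ contribute distinct vertices to $B_\pi(v)\setminus D$. The expected number of paths of $\mathcal P_\pi$ meeting $D$ is $\lceil s\rceil\,\mathrm{cov}(D)$. So for every $v\in C$ and every thin $D$,
$$\mathbb E|B_\pi(v)\setminus D|\ge\lceil s\rceil\,(0.9-\mathrm{cov}(D))\ge s/5.\tag{3}$$

To order $C$, apply Proposition 10 and restrict the layout to $C$. List its parts consecutively, ordering each as follows.

1. A singleton needs no further work.
2. A thin part $D$ is a proper subset of $V$. Order it by the induction hypothesis, applied to $H[D]$ and the restriction of $\pi$.
3. A part of the third type is $1.1s$-coherent. Indeed, linkedness supplies the paths when $K_\pi\ne\emptyset$, and the other outcomes may copy any of these families. Order this part by the present procedure, at scale $1.1s$.

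Start with $C=V$ and $s=1$, and let $\sigma$ be the resulting order. Each vertex $v$ eventually falls in a singleton or a thin part $D$, at some scale $s=1.1^j$. Let $b$ be the size of its bag in the order chosen for $H[D]$. Applying (L2) once per scale gives
$$|B_\sigma(v)|\le2W\sum_{i=0}^j1.1^i+b\le22Ws+b.$$

If $D$ is a singleton, then $b=1\le s$, while coherence gives $\mathbb E|B_\pi(v)|\ge0.9s$. The required bound follows. If $D$ is thin, then induction, (L1) and (3) give
$$|B_\sigma(v)|\le\kappa s/5+\kappa\,\mathbb E|B_\pi(v)\cap D|\le\kappa\,\mathbb E|B_\pi(v)|.$$

The induction visits a laminar family of at most $2n$ vertex sets. For each there are $O(\log n)$ scales, and at most $n$ disjoint coherent sets per scale. The running time is therefore polynomial. ∎

## 6. Approximating pathwidth and cutwidth

**Proof of Theorem 2.** Let $k=\mathrm{pw}(G)+1$. Let $\gamma\ge1$ be the ratio in (E3) for graphs with at most $3n$ vertices, using the planar ratio if $G$ is planar. Let $G'$ be $G$ with one new leaf $v'$ attached to each vertex $v$.

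*The average-case oracle.* Given a positive probability measure $\mu$ on $V(G)$, attach $\lceil n\mu(v)\rceil$ leaves to each vertex $v$ of $G$. The resulting graph $G_\mu$ has at most $3n$ vertices and pathwidth at most $k$, and it is planar if $G$ is. It therefore has an interval supergraph with at most $3nk$ edges. Using (E3), find one, $J$, with at most $3\gamma nk$ edges.

Order the vertices by their right endpoints in an interval representation of $J$. If $w$ comes after $u$ and has a neighbor at or before $u$, then the interval of $w$ contains the right endpoint of $u$. So the bag of $u$ in $G_\mu$ contains only $u$ and later $J$-neighbors of $u$. The bag sizes thus sum to at most $3n+|E(J)|\le6\gamma nk$.

For each $v$, keep the attached leaf with the smallest bag, call it $v'$, and delete the other attached leaves. We obtain an order $\pi$ of $G'$ with
$$\sum_v\mu(v)\,|B_\pi(v')|\le6\gamma k.$$

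*Rounding.* Apply Lemma 7 with losses $|B_\pi(v')|\le2n$, and then Theorem 4. We get an order $\sigma$ of $G'$ with $|B_\sigma(v')|\le b:=18\kappa\gamma k$ for all $v\in V(G)$.

Replace each $v'$ by $v$ in all bags of $\sigma$. Since this contracts edges, the result is a path decomposition of $G$. Call a bag *small* if its size is at most $b$. Every vertex of $G$ lies in a small bag. Hence each vertex of any other bag lies in the nearest small bag to its left or the nearest small bag to its right. All bags therefore have size at most $2b=O(\gamma k)$. This proves the statements about pathwidth.

*Cutwidth.* We use the standard reduction to the line graph $\Gamma$ of $G$, which has at most $n^2$ vertices. Assume that $G$ has no isolated vertices.

Take an optimal cutwidth order of $G$, and let bag $i$ consist of the edges whose span contains position $i$. Each such edge crosses the gap just before or just after that position. These bags form a path decomposition of $\Gamma$, so $\mathrm{pw}(\Gamma)+1\le2\,\mathrm{cw}(G)$.

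Conversely, take a path decomposition of $\Gamma$. The edges at a vertex $v$ form a clique of $\Gamma$, so they lie in a common bag, say bag $g(v)$. Sort $V(G)$ by $g$. Every edge crossing the gap just after $v$ belongs to bag $g(v)$. So the cutwidth of this order is at most the largest bag size. Applying the pathwidth algorithm to $\Gamma$ completes the proof. ∎
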